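\documentclass[11pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\frg}{\mathfrak{g}}
\newcommand{\frk}{\mathfrak{k}}
\newcommand{\frp}{\mathfrak{p}}
\newcommand{\frn}{\mathfrak{n}}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbH}{\mathbb{H}}
\newcommand{\aq}{A_{\mathfrak{q}}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Spin}{\mathrm{Spin}_G}
\newcommand{\half}{\tfrac12}

\begin{document}

\title[A Lefschetz principle for $U(p,q)$]{A Lefschetz principle for the unitary dual
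and the Dirac series of $U(p,q)$ and its coverings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be the universal covering group of $U(p,q)$. At each infinitesimal character, we
embed the Harish-Chandra modules of $G$ into the modules of a graded Hecke algebra of
type $B$. The embedding respects Langlands parameters, an irreducible module is unitary if
and only if its image is, and the Dirac cohomology of unitary modules is preserved.
Consequently, unitarity for $U(p,q)$ is decided by Iwahori-spherical representations of
$p$-adic odd orthogonal groups, and unitarity for the nonlinear coverings is decided by
those of $p$-adic quaternionic unitary groups.
\end{abstract}

\subjclass[2020]{Primary 22E46; Secondary 20C08, 22E50.}
\keywords{Dirac cohomology, graded Hecke algebra, nonlinear covering, unitary representation.}
\maketitle

\section{Introduction}

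Let $V=V^+\oplus V^-$ be a Hermitian space of signature $(p,q)$, and put $n=p+q$. Let $G$
be the universal covering group of $U(p,q)$. Its complexified Lie algebra is
$$
\frg=\gl(V)=\frk\oplus\frp,\qquad \frk=\gl(V^+)\oplus\gl(V^-).
$$
For $\alpha,\beta\in\bbR/\bbZ$, a Harish-Chandra module of $G$ has \emph{type}
$(\alpha,\beta)$ if the highest weights of its $\frk$-types lie in
$(\alpha+\bbZ)^p\times(\beta+\bbZ)^q$. Every irreducible unitary module has a type. Up to
a twist by a character, the module comes from $U(p,q)$ exactly when $\alpha=\beta$.
Otherwise we call it \emph{genuine}. An infinitesimal character $\lambda$ is a multiset of
$n$ complex numbers, called its \emph{entries}.

Let $\Spin$ be the spin module of the Clifford algebra of $\frp$, and let $D$ be
Parthasarathy's Dirac operator on $X\otimes\Spin$. The \emph{Dirac cohomology} of $X$ is
$H_D(X)=\ker D/(\ker D\cap\operatorname{im}D)$. The irreducible unitary modules with
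$H_D(X)\neq0$ are the \emph{Dirac series}. Write $\rho_c$ for the half sum of the positive
roots of $\frk$. For unitary modules, the theorem of Huang and Pand\v zi\'c and the formula
for $D^2$ combine as follows.

\begin{thm}[\cite{HP}]\label{thm-HP}
Let $X$ be irreducible and unitary with infinitesimal character $\lambda$. Then $H_D(X)$ is
the sum of the isotypic components of $X\otimes\Spin$ whose highest weight $\mu$ is such
that $\mu+\rho_c$ is a permutation of $\lambda$.
\end{thm}

Dong and Wong \cite{DW} computed the Dirac index of the weakly fair $\aq(\lambda)$ modules
of $U(p,q)$, building on Trapa \cite{T}, as a step towards the Dirac series and the unitary
dual. Later work gives general bounds on the unitary dual \cite{W,DM}, and treats
$U(p,2)$ completely \cite{WZ,WDZZ}. The unitary dual of $p$-adic classical groups has been
studied by quite different methods, see for instance \cite{AM}. The \emph{Lefschetz
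principle} predicts that the real and $p$-adic problems should be the same. For spherical
representations of split classical groups this is a theorem of Barbasch \cite{B}. We prove
a Lefschetz principle for all irreducible representations of $U(p,q)$ and of all its
coverings.

Fix a type $(\alpha,\beta)$ and an infinitesimal character $\lambda$. Choose
$a\in\alpha+\bbZ$ and $b\in\beta+\bbZ$, and let $\chi$ be the character
$\det^a\boxtimes\det^b$ of $\frk$. Put
\begin{equation}\label{eq-data}
\kappa=\frac{a-b+p-q}{2},\qquad m=\sum_i\lambda_i-pa-qb,\qquad
\hat x=x-\frac{a+b}{2}\quad(x\in\bbC).
\end{equation}
We always arrange that $\kappa>0$. Etingof, Freund and Ma \cite{EFM} showed that
$$
F(X)=\Hom_{\frk}(\chi\otimes V^{\otimes m},X)
$$
is a module for the graded Hecke algebra $\bbH=\bbH_m(\kappa)$ of type $B_m$. We keep
$a-b$, and hence $\kappa$, fixed, and we let $a$ and $b$ tend to $-\infty$.

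\begin{thm}\label{thm-main}
For all sufficiently negative $a$, the functor $F$ is exact and fully faithful on the
Harish-Chandra modules of type $(\alpha,\beta)$ and infinitesimal character $\lambda$. For
each irreducible such module $X$, the following hold.
\begin{itemize}
\item[(a)] $F(X)$ is irreducible, and $X$ is unitary if and only if $F(X)$ is unitary.
\item[(b)] $F$ takes the standard module of $X$ to the standard module of $F(X)$. The
Langlands parameter of $F(X)$ is given by Theorem \ref{thm-langlands}.
\item[(c)] If $X$ is unitary, then $H_D(X)$ and $H_D(F(X))$ have the same multiplicities,
in the sense of Theorem \ref{thm-dirac}. In particular, $X$ is a Dirac series if and only
if $F(X)$ is.
\end{itemize}
\end{thm}

See Remark \ref{rmk-bound} for an explicit bound on $a$. Recall that unitary induction
reduces the unitary dual to the case of real infinitesimal character. Let $\mathsf k$ be a
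non-archimedean local field of characteristic zero. Let $\mathsf G_m$ be the split group
$SO(2m+1,\mathsf k)$ if $\alpha=\beta$. If $\alpha\ne\beta$, let it be the non-split inner
form of $PGSp(4m,\mathsf k)$, which is an adjoint quaternionic unitary group.

\begin{thm}\label{thm-padic}
Let $\lambda$ be real. For suitable $m$, there is an explicit injection $X\mapsto\pi(X)$
from the irreducible modules of type $(\alpha,\beta)$ and infinitesimal character $\lambda$
to the irreducible Iwahori-spherical representations of $\mathsf G_m$, such that $X$ is
unitary if and only if $\pi(X)$ is unitary.
\end{thm}

Thus the genuine representations of a nonlinear real group are governed by a linear
$p$-adic group, which does not depend on the covering. This has a consequence for $G$ alone.

\begin{cor}\label{cor-cover}
Let $\alpha\neq\beta$. The irreducible modules of type $(\alpha,\beta)$ with real
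infinitesimal character are in bijection with those of type $(\half,0)$, and the bijection
preserves unitarity in both directions. Hence one nonlinear double covering determines the
whole genuine unitary dual of $G$.
\end{cor}

Let us say what was known about $F$. It is an analogue of the functor of Arakawa and Suzuki
\cite{AS}. Ma \cite{Ma} and Ciubotaru and Trapa \cite{CT} evaluated it on minimal principal
series. It is shown in \cite{CT} that $F$ takes unitary modules to unitary modules, and
this is applied there to spherical representations. Chan and Wong \cite{CW} related
$GL(n,\bbC)$ to $p$-adic general linear groups by a similar functor. Deng, Huang, Xu and
Zhao \cite{DHXZ} compared the Langlands parameters and Arthur packets of $U(p,q)$ with
those of $p$-adic classical groups by geometric methods. The new points here are the
treatment of all irreducible modules and all coverings, the converse implication in (a),
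and the comparison of Dirac cohomology. The last one rests on the observation that $\Spin$
is the odd factor in a typical character of $\gl(p|q)$.

Our results are an equivalence of two unitarity problems. They do not list the unitary
dual of $G$, and the map $X\mapsto\pi(X)$ is not onto.

The paper is organized as follows. Section 2 collects facts on graded Hecke algebras.
Parts (a), (b) and (c) of Theorem \ref{thm-main} are proved in Sections 3, 4 and 5
respectively. Section 6 varies the parameter $\kappa$ and passes to $p$-adic groups.

\section{Graded Hecke algebras of type $B$}

Let $W$ be the group of signed permutations of $m$ letters. Denote its sign changes by
$\varepsilon_1,\dots,\varepsilon_m$, and put $s_i=(i\ i+1)$ for $i<m$ and
$s_m=\varepsilon_m$. The algebra $\bbH=\bbH_m(\kappa)$ is generated by $\bbC[W]$ and
$\bbC[u_1,\dots,u_m]$, subject to
\begin{equation}\label{eq-rel}
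u_is_i-s_iu_{i+1}=1\quad(i<m),\qquad u_ms_m+s_mu_m=2\kappa,
\end{equation}
and to $s_iu_j=u_js_i$ whenever $s_i$ fixes the $j$-th coordinate. It is also generated by
$W$ and the elements
\begin{equation}\label{eq-tilde}
\tilde u_m=u_m-\kappa\varepsilon_m+\half\sum_{j<m}(j\ m)(1-\varepsilon_j\varepsilon_m),
\qquad \tilde u_i=(i\ m)\,\tilde u_m\,(i\ m).
\end{equation}
Hermitian and unitary modules are defined by the star operation $w^*=w^{-1}$,
$\tilde u_i^*=-\tilde u_i$. The irreducible representations of $W$ are the
$\sigma(\xi,\eta)$, where $\xi,\eta$ are partitions of total size $m$. The sign changes act
trivially on $\sigma(\xi,\emptyset)$.

A \emph{weight} of a finite-dimensional module is a joint eigenvalue $(\nu_1,\dots,\nu_m)$
of the $u_i$. The central character of an irreducible module $M$ is recorded by
$Q_M(t)=\prod_i(t^2-\nu_i^2)$, for any weight $\nu$.

\subsection{Langlands classification}
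Call $M$ \emph{tempered} if $\re(\nu_1+\dots+\nu_j)\ge0$ for all weights $\nu$ and all $j$.
This differs from the convention of \cite{BM,E} by the automorphism $s_i\mapsto-s_i$,
$u_i\mapsto-u_i$, which preserves unitarity. If $\ell=A-B+1$ is a positive integer, let
$\Delta(A,B)$ be the character of the graded Hecke algebra of $S_\ell$ with $s_i=1$ and
weight $(A,A-1,\dots,B)$. We write $\Delta_1\times\dots\times\Delta_d\rtimes M_0$ for the
module coinduced from $\Delta_1\boxtimes\dots\boxtimes\Delta_d\boxtimes M_0$.

\begin{thm}\label{thm-LH}
\emph{(a) (\cite{E})} Let $M_0$ be irreducible and tempered, and suppose that
$\re(A_1+B_1)\le\dots\le\re(A_d+B_d)<0$. Then the standard module
$\Delta(A_1,B_1)\times\dots\times\Delta(A_d,B_d)\rtimes M_0$ has a unique irreducible
submodule. Every irreducible module arises in this way.

\emph{(b) (\cite{S})} The irreducible tempered modules with real weights have linearly
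independent restrictions to $W$.
\end{thm}

By (a) and Frobenius reciprocity, an irreducible module is non-tempered if and only if
\begin{equation}\label{eq-nontemp}
\text{it has a weight }(A,A-1,\dots,B,\dots)\text{ with }\re(A+B)<0.
\end{equation}

\subsection{Dirac cohomology}
Let $S$ be a simple module of the Clifford algebra of $\bbC^m$, with generators $c_i$. The
Dirac cohomology $H_D(M)$ is defined in \cite{BCT} by the operator
$\sum_i\tilde u_i\otimes c_i$ on $M\otimes S$. It is a genuine representation of the pin
cover $\widetilde W$. The irreducible genuine representations are the
$\sigma(\gamma,\emptyset)\otimes S'$, where $\gamma$ is a partition of $m$ and $S'$ is one
of the (one or two) simple Clifford modules \cite{St}. Let $h_\gamma(M)$ be the total
multiplicity in $H_D(M)$ of those attached to $\gamma$. Put
$$
Q_\gamma(t)=\prod_{(i,j)\in\gamma}\big(t^2-(\kappa+j-i)^2\big).
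$$

\begin{prop}\label{prop-HD}
Let $M$ be irreducible and unitary. If $Q_M\ne Q_\gamma$, then $h_\gamma(M)=0$. If
$Q_M=Q_\gamma$, then
$$
h_\gamma(M)=\sum_{\xi,\eta}c^\gamma_{\xi,\eta^t}\,[M:\sigma(\xi,\eta)],
$$
where the $c^\gamma_{\xi,\eta^t}$ are Littlewood--Richardson coefficients.
\end{prop}

\begin{proof}
We use two facts from \cite{BCT,COT}. Any $\widetilde W$-type in $H_D(M)$ determines the
central character of $M$. The square of the Dirac operator acts on each isotypic component
of $M\otimes S$ by a scalar, which depends only on the $\widetilde W$-type and the central
character.

Now $\sigma(\gamma,\emptyset)$ extends to $\bbH$ with all $\tilde u_i=0$. The $u_i-\kappa$
then act as Jucys--Murphy elements, so the central character is $Q_\gamma$. The Dirac
operator of this module is zero. This gives the first assertion. It also shows that, if
$Q_M=Q_\gamma$, the square of the Dirac operator vanishes on the components of $M\otimes S$
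attached to $\gamma$. By unitarity, the operator itself vanishes there. Therefore
$$
h_\gamma(M)=\dim\Hom_W\big(\sigma(\gamma,\emptyset)\otimes{\textstyle\bigwedge}\,\bbC^m,M\big).
$$
Finally $\bigwedge^j\bbC^m=\sigma((m-j),(1^j))$, and so
$\sigma(\gamma,\emptyset)\otimes\bigwedge\bbC^m=\bigoplus c^\gamma_{\xi,\eta^t}\,\sigma(\xi,\eta)$.
\end{proof}

\section{The functor and unitarity}

From now on all modules have type $(\alpha,\beta)$. We write $F_m$ for $F$ when $m$ has to
be displayed. The functor is exact, and it makes sense on all $\frg$-modules which are
direct sums of finite-dimensional irreducible $\frk$-modules.

\subsection{The action of $\bbH$}
Identify $F(X)$ with the $\chi$-isotypic part of $X\otimes(V^*)^{\otimes m}$, and number the
factors $0,1,\dots,m$. Let $e_{jk}$ be the matrix units for an orthonormal basis adapted to
$V^\pm$. Put $\Omega=\sum e_{jk}\otimes e_{kj}=\Omega^{\frk}+\Omega^{\frp}$, according as
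$e_{jk}$ lies in $\frk$ or $\frp$. Let $J=\pm1$ on $V^\pm$. The group $S_m$ permutes the
factors, $\varepsilon_i$ acts by $J$ on the $i$-th factor, and
$$
u_i=-\Omega_{0i}-\sum_{0<j<i}(j\ i)-\frac{a+b+n}{2}.
$$
We include the proof of the following known lemma in order to fix the constants.

\begin{lemma}[\cite{EFM,CT}]\label{lem-action}
These operators make $F(X)$ an $\bbH$-module, on which $\tilde u_i=-\Omega^{\frp}_{0i}$. We
have
\begin{equation}\label{eq-Wtypes}
F(X)|_W=\bigoplus_{\xi,\eta}
\Hom_{\frk}(\chi\otimes S_\xi V^+\otimes S_\eta V^-,X)\otimes\sigma(\xi,\eta),
\end{equation}
where $S_\xi$ is the Schur functor. An invariant Hermitian form on $X$ induces one on
$F(X)$, and \eqref{eq-Wtypes} preserves the signatures on the multiplicity spaces.
\end{lemma}

\begin{proof}
On $V^*\otimes V^*$, the operator $\Omega$ is the flip. This gives all the relations except
the second one in \eqref{eq-rel}. Since $\frk$ acts by $\chi$, the sum
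$\sum_{0\le j<m}\Omega^{\frk}_{jm}$ equals $-a-p$ where $\varepsilon_m=1$, and $-b-q$ where
$\varepsilon_m=-1$. Hence
$$
u_m=\kappa\varepsilon_m-\Omega^{\frp}_{0m}
-\half\sum_{0<j<m}(j\ m)(1-\varepsilon_j\varepsilon_m).
$$
The last two terms anticommute with $\varepsilon_m$. This gives the remaining relation and
the formula for $\tilde u_i$. Equation \eqref{eq-Wtypes} is Schur--Weyl duality.

Give $V^*$ the positive definite form with $e_{jk}^*=e_{kj}$. On $X$ we have
$e_{jk}^*=e_{kj}$ for $e_{jk}\in\frk$, and $e_{jk}^*=-e_{kj}$ for $e_{jk}\in\frp$. For the
product form, $W$ is therefore unitary, $\Omega^{\frk}_{0i}$ is self-adjoint and
$\Omega^{\frp}_{0i}$ is skew-adjoint.
\end{proof}

We call a $\frk$-type \emph{visible} if the first $p$ entries of its highest weight are at
least $a$ and the last $q$ entries are at least $b$. The $\frk$-types of $X$ which
contribute to \eqref{eq-Wtypes} are exactly the visible ones. Each $\frk$-type becomes
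visible as $a\to-\infty$.

\begin{prop}\label{prop-gen}
Put $\mathbf P=U(\frg)\otimes_{U(\frk)}(\chi\otimes V^{\otimes m})$, so that
$F=\Hom_{\frg}(\mathbf P,-)$. The algebra $\End_{\frg}(\mathbf P)^{\rm op}$ of
endomorphisms of $F$ is generated by $\bbH$ and the center $Z(\frg)$ of $U(\frg)$.
\end{prop}

\begin{proof}
Filter $\mathbf P$ by the degree in $\frp$. The associated graded space of
$\End_{\frg}(\mathbf P)=F(\mathbf P)$ is the space of $GL(V^+)\times GL(V^-)$-equivariant
polynomial maps $\frp\to\End(V^{\otimes m})$. By the first fundamental theorem of invariant
theory, this space is spanned by complete contractions. A closed loop in a contraction
gives a factor $\operatorname{tr}Z^{2j}$, where $Z\in\frp$ is the variable. An open path
gives a power of $Z$ composed with a projection onto $V^\pm$. So the space is spanned by
the maps
$$
Z\longmapsto\prod_j(\operatorname{tr}Z^{2j})^{r_j}\cdot
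(Z^{d_1}\otimes\dots\otimes Z^{d_m})\,w,\qquad w\in W.
$$
Up to sign, $Z$ in the $i$-th factor is the symbol of $\tilde u_i$. Moreover
$\operatorname{tr}Z^{2j}$ is the symbol of the central element
$\sum e_{i_1i_2}e_{i_2i_3}\cdots e_{i_{2j}i_1}$. The result follows by induction on the
degree.
\end{proof}

\subsection{Central characters}
Suppose that $pq>0$. Let $L\subset V$ be an isotropic line, put $\Pi=L+JL$, and let
$V^\flat=\Pi^\perp$. The stabilizer of $L$ in $U(p,q)$ has Levi factor
$\bbC^\times\times U(V^\flat)$, where $z\in\bbC^\times$ acts on $L$ by $z$. For
$x+y\in\alpha+\beta+\bbZ$, let $I(x,y;X^\flat)$ be the module of type $(\alpha,\beta)$
obtained by normalized induction from $z^x\bar z^{-y}\boxtimes X^\flat$. Its infinitesimal
character is that of $X^\flat$ with $x$ and $y$ adjoined. Iterating, we get
$I(x_1,y_1;\dots;x_d,y_d;X_0)$. We keep the same $a$ and $b$ for the smaller groups, so
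that $\kappa$ does not change.

If $X$ has infinitesimal character $\lambda$, each composition factor of $X\otimes V^*$ has
infinitesimal character obtained by \emph{lowering} an entry $x$ to $x-1$. Comparing
Casimir operators, we see that $\Omega$ has generalized eigenvalue $-x-\frac{n-1}2$ on that
summand. Equivalently,
\begin{equation}\label{eq-lower}
u_1\text{ has generalized eigenvalue }\hat x-\half.
\end{equation}
The same applies to $u_i$, with $X\otimes(V^*)^{\otimes(i-1)}$ in place of $X$.

For a multiset $\lambda$, put $R_\lambda(t)=\prod_i(t+\hat\lambda_i)/(t-\hat\lambda_i)$. Let
$R_0$ be this function for the multiset with shifted entries
\begin{equation}\label{eq-base}
\kappa+\half-i\quad(1\le i\le p),\qquad -\kappa+p+\half-j\quad(1\le j\le q).
\end{equation}
Opposite entries cancel, so $R_0$ depends only on $\kappa$ and $p-q$. Lowering one entry
$x$ divides $R_\lambda$ by
\begin{equation}\label{eq-step}
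\frac{(t+\half)^2-\nu^2}{(t-\half)^2-\nu^2},\qquad\text{where }\nu=\hat x-\half.
\end{equation}

\begin{lemma}\label{lem-central}
Let $X$ have infinitesimal character $\lambda$. For any weight $\nu$ of $F(X)$, the
polynomial $Q=\prod_i(t^2-\nu_i^2)$ satisfies $Q(t+\half)/Q(t-\half)=R_\lambda(t)/R_0(t)$.
\end{lemma}

\begin{proof}
By \eqref{eq-lower}, the weight $\nu$ records $m$ lowerings, which lead from $\lambda$ to
the infinitesimal character $\lambda'$ of an irreducible module $Y$ containing $\chi$. By
\eqref{eq-step}, it suffices to show that $R_{\lambda'}=R_0$. Embed $Y$ in a minimal
principal series $I(x_1,y_1;\dots;x_r,y_r;Y_0)$, with $r=\min(p,q)$. Frobenius reciprocity
gives $\hat x_i+\hat y_i=0$ for all $i$. It also gives $Y_0=\det^a$ if $p\ge q$, and
$Y_0=\det^b$ if $q\geq p$. The shifted entries of $Y_0$ are what remains of
\eqref{eq-base} after removing $r$ opposite pairs.
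\end{proof}

We now impose the condition
\begin{equation}\label{eq-deep}
\max(a,b)\le\re x-n\quad\text{for every entry $x$ of $\lambda$}.
\end{equation}
Then all $\re\hat\lambda_i$ are positive. So $R_\lambda$ has exactly $n$ poles, counted
with multiplicity, and they determine $\lambda$.

\begin{proof}[Proof of Theorem \ref{thm-main}, up to and including \emph{(a)}]
There are finitely many irreducible modules of the given type and infinitesimal character.
Take $a$ so negative that \eqref{eq-deep} holds and each of them has a visible
$\frk$-type. The largest quotient of $\mathbf P$ with infinitesimal character $\lambda$ is
then a projective generator of the category. By Proposition \ref{prop-gen}, $F$ is an
equivalence onto the category of finite-dimensional modules of a quotient algebra of
$\bbH$. In particular it is fully faithful and preserves irreducibility.

If $X$ is unitary, so is $F(X)$ by Lemma \ref{lem-action}. Conversely, let $F(X)$ be
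unitary. The same lemma shows that $F$ commutes with taking Hermitian duals. Thus
$F(X^h)\cong F(X)$. By Lemma \ref{lem-central}, $X^h$ has infinitesimal character
$\lambda$, and hence $X^h\cong X$.

Take $a$ so negative, in addition, that each of the finitely many Hermitian non-unitary
irreducible modules has an indefinite form on its visible $\frk$-types. If $X$ were one of
them, $F(X)$ would carry an indefinite invariant form. This is impossible, since the
invariant form on an irreducible module is unique up to a real scalar.
\end{proof}

\begin{remark}\label{rmk-bound}
If $\lambda$ is real and $\alpha-\beta$ is rational, then \eqref{eq-deep} alone is
sufficient. After a twist we are on a finite covering, and $X$ is Hermitian. Vogan's
signature theorem \cite[Theorem 1.5]{V} writes the positive and the negative part of $X$ as
integer combinations of $\frk$-characters of irreducible tempered modules with real
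infinitesimal character. Its proof only passes to composition factors of standard modules
and moves pairs of entries $x,y$ towards their mean. So these tempered modules have all
entries at least $\min\lambda$. Their lowest $\frk$-types have all entries at least
$\min\lambda-n$, and are thus visible. A nonzero part contains the smallest of the lowest
$\frk$-types which occur in its expansion. We do not use this remark below.
\end{remark}

\section{Langlands parameters}

\subsection{Parabolic induction}

\begin{prop}\label{prop-ind}
Put $\ell=\hat x+\hat y\in\bbZ$. Then $F_m(I(x,y;X^\flat))=0$ unless $0\le\ell\le m$, in
which case
$$
F_m(I(x,y;X^\flat))\cong\Delta(\hat x-\half,\half-\hat y)\rtimes F_{m-\ell}(X^\flat).
$$
The factor $\Delta$ is omitted when $\ell=0$.
\end{prop}

\begin{proof}
Write $I=I(x,y;X^\flat)$. For $f\in F_m(I)$, let $\bar f$ be $f$ followed by evaluation at
the identity. By Frobenius reciprocity, $f\mapsto\bar f$ is a bijection onto the maps
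$\chi\otimes V^{\otimes m}\to X^\flat$ which are equivariant for $\frk^\flat$ and for the
scalars on $\Pi$. The latter condition says that $\bar f$ vanishes on every summand of
$(\Pi\oplus V^\flat)^{\otimes m}$ which does not have exactly $\ell$ factors $\Pi$. This
proves the vanishing, and gives
\begin{equation}\label{eq-dim}
\dim F_m(I)=2^\ell\binom m\ell\dim F_{m-\ell}(X^\flat).
\end{equation}

\emph{The case $\ell=0$.} Here $f\mapsto\bar f$ is a $W$-isomorphism onto $F_m(X^\flat)$,
and we have to compare the actions of $\tilde u_i$. For $v\in(V^\flat)^{\otimes m}$,
$$
(\tilde u_if)(v)=\sum_ZZ\cdot f(Z^\vee_{(i)}v),
$$
where $Z$ and $Z^\vee$ run over dual bases of $\frp$, and the subscript indicates the
factor. Write $\frp=\frp^\flat\oplus(\frp\cap\gl(\Pi))\oplus\frp'$, where $\frp'$
interchanges $\Pi$ and $V^\flat$. After evaluation at the identity, the first summand
contributes $(\tilde u_i\bar f)(v)$. The second one kills $v$.

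For $Z\in\frp'$, write $Z=N_Z+C_Z$, with $N_Z$ in the nilradical of the parabolic and
$C_Z\in\frk$ interchanging $\Pi$ and $V^\flat$. Evaluation at the identity kills the image
of $N_Z$. So the third summand contributes $\sum_Z\bar f(C_Z\cdot Z^\vee_{(i)}v)$. When
$C_Z$ acts on a factor other than the $i$-th, two factors lie in $\Pi$ and the term
vanishes. What remains is $\bar f(T_{(i)}v)$, with $T=\sum_ZC_ZZ^\vee\in\End(V^\flat)$.
This operator commutes with $\frk^\flat$ and anticommutes with $J$. Hence it is zero.

\emph{The case $\ell>0$.} Restriction $V^*\to L^*$ and the tensor identity give
$\frg$-maps $I(x,y;X^\flat)\otimes V^*\to I(x-1,y;X^\flat)$. Composing $\ell$ of them and
using the previous case, we obtain
$$
r\colon F_m(I)\longrightarrow F_{m-\ell}(I(x-\ell,y;X^\flat))\cong F_{m-\ell}(X^\flat).
$$
Explicitly, $r(f)$ is the restriction of $\bar f$ to
$L^{\otimes\ell}\otimes(V^\flat)^{\otimes(m-\ell)}$. By naturality, $r$ commutes with the
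algebra $\bbH_{m-\ell}$ of the last $m-\ell$ factors. It is invariant under
$s_1,\dots,s_{\ell-1}$. By \eqref{eq-lower}, $ru_i=(\hat x+\half-i)r$ for $i\le\ell$. So
$r$ induces an $\bbH$-map to the coinduced module in the statement.

Since $L+JL=\Pi$, the $W$-translates of
$L^{\otimes\ell}\otimes(V^\flat)^{\otimes(m-\ell)}$ span all summands with exactly $\ell$
factors $\Pi$. Thus this map is injective. It is bijective by \eqref{eq-dim}.
\end{proof}

\subsection{Tempered modules}
Temperedness for $G$ is understood modulo the center, see \cite{Wo}. By the Langlands
classification, each irreducible $X$ is the unique irreducible submodule of a standard
module
\begin{equation}\label{eq-std}
I(x_1,y_1;\dots;x_d,y_d;X_0),\qquad\re(x_1-y_1)\le\dots\le\re(x_d-y_d)<0,
\end{equation}
with $X_0$ irreducible and tempered, hence unitary.

\begin{lemma}\label{lem-entry}
Let $Y$ be irreducible and unitary, with a visible $\frk$-type. Then every entry $w$ of its
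infinitesimal character satisfies $\re w\ge\min(a,b)-\frac{n-1}2$.
\end{lemma}

\begin{proof}
We may assume that $\re w$ is minimal. Lowering $w$ is then a translation off a wall or
within a facet. So the corresponding summand $E$ of $Y\otimes V^*$ is nonzero
\cite[Chapter VII]{KV}. By adjunction, $Y$ embeds in $E\otimes V$. If $\tau$ is a visible
highest weight of $Y$, then $E$ contains a $\frk$-type $\tau'=\tau-e_j$.

The $\tau'$-isotypic part of $Y\otimes V^*$ is a finite-dimensional Hilbert space, on which
$\Omega$ has the eigenvalue $-w-\frac{n-1}{2}$. There $\Omega^{\frp}$ is skew-adjoint and
$\Omega^{\frk}$ is self-adjoint. So $-\re w-\frac{n-1}2$ is at most the largest eigenvalue
of $\Omega^{\frk}$. On the part coming from the $\frk$-type $\tau'+e_i$ of $Y$, the operator
$\Omega^{\frk}$ acts by $-(\tau'_i+1)-(p-i)$ if $i\le p$, and by $-(\tau'_i+1)-(n-i)$ if
$i>p$. Each of these is at most $-\tau_i\le-\min(a,b)$.
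\end{proof}

\begin{prop}\label{prop-temp}
Let $X$ be irreducible and tempered, with $F(X)\neq0$, and assume \eqref{eq-deep}. Then
$F(X)$ is irreducible and tempered.
\end{prop}

\begin{proof}
Irreducibility follows from Proposition \ref{prop-gen}. Suppose that $F(X)$ has a weight as
in \eqref{eq-nontemp}, and put $j=A-B+1$. By \eqref{eq-lower}, some composition factor $Y$
of $X\otimes(V^*)^{\otimes j}$ has $F_{m-j}(Y)\ne0$, and its infinitesimal character is
obtained from $\lambda$ by replacing an entry $x$ with $\hat x=A+\half$ by an entry $w$
with $\hat w=B-\half$. By \eqref{eq-deep},
$$
\re\hat w<-\re\hat x\le-n-\half|a-b|.
$$

Write the standard module of $Y$ as $I(x_1,y_1;\dots;x_d,y_d;Y_0)$. By Proposition
\ref{prop-ind}, all $\hat x_i+\hat y_i$ are non-negative and $Y_0$ has a visible
$\frk$-type. By Lemma \ref{lem-entry}, $w$ is not an entry of $Y_0$. All the other entries
of $Y$ have positive shifted real part. Hence $w=x_i$ for some $i$, and
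$$
\re(y_1-x_1)\ge\re(y_i-x_i)\ge-2\re\hat w=1-2\re B>1+\re(A-B)=j.
$$

On the other hand, the matrix coefficients of $Y$ are sums of products of those of $X$ and
of $(V^*)^{\otimes j}$. Along $z\in\bbR_{>1}\subset\bbC^\times$, the latter grow at most
like $z^j$. Since $X$ is tempered, the leading exponent of $Y$ in this direction satisfies
$\re(y_1-x_1)\le j$. This is a contradiction.
\end{proof}

The following result is Theorem \ref{thm-main}(b).

\begin{thm}\label{thm-langlands}
Let $X$ be the irreducible submodule of \eqref{eq-std}. Assume \eqref{eq-deep} and
$F(X)\ne0$. Then $F$ takes \eqref{eq-std} to the standard module
$$
\Delta(\hat x_1-\half,\half-\hat y_1)\times\dots\times
\Delta(\hat x_d-\half,\half-\hat y_d)\rtimes F(X_0),
$$
and $F(X)$ is its unique irreducible submodule. If $\lambda$ is real, then $F(X_0)$ is the
unique irreducible tempered module with real weights whose restriction to $W$ is given by
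\eqref{eq-Wtypes}.
\end{thm}

\begin{proof}
The two ends of the $i$-th segment add up to $x_i-y_i$. Now apply Propositions
\ref{prop-ind} and \ref{prop-temp}, the exactness of $F$, and Theorem \ref{thm-LH}.
\end{proof}

In particular, the multiplicities of irreducible modules in standard modules agree on the
two sides, for every covering of $U(p,q)$.

\section{Dirac cohomology}

Call a partition $\gamma$ \emph{typical} for $(p,q)$ if it contains the rectangle with $p$
rows and $q$ columns, but not the box $(p+1,q+1)$. For such $\gamma$, let $E_\gamma$ be the
$\frk$-type with highest weight
$$
\big(a+\gamma_1-\tfrac q2,\dots,a+\gamma_p-\tfrac q2\ \big|\
b+\gamma^t_1-\tfrac p2,\dots,b+\gamma^t_q-\tfrac p2\big),
$$
and let $\lambda(\gamma)$ be the sum of this weight and $\rho_c$. Its shifted entries are
\begin{equation}\label{eq-lg}
\kappa+\gamma_i-i+\half\quad(1\le i\le p),\qquad
-\kappa+\gamma^t_j-j+\half\quad(1\le j\le q).
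\end{equation}
The following result is Theorem \ref{thm-main}(c).

\begin{thm}\label{thm-dirac}
Let $X$ be irreducible and unitary, and assume \eqref{eq-deep}. Every $\frk$-type in
$H_D(X)$ is of the form $E_\gamma$, for a typical partition $\gamma$ of $m$. For each
partition $\gamma$ of $m$,
$$
h_\gamma(F(X))=\begin{cases}[H_D(X):E_\gamma]&\text{if $\gamma$ is typical},\\
0&\text{otherwise}.\end{cases}
$$
\end{thm}

\begin{proof}
Let $\mu$ be a highest weight in $H_D(X)$. By Theorem \ref{thm-HP} and \eqref{eq-deep}, its
first $p$ entries lie in $a+\frac q2+\bbZ_{\ge0}$ and its last $q$ entries lie in
$b+\frac p2+\bbZ_{\geq0}$. So it is the highest weight of some $E_\gamma$. Adding up the
entries gives $|\gamma|=m$.

\emph{Multiplicities.} Consider the hook Schur module
$$
HS_\gamma=\bigoplus_{\xi,\eta}c^\gamma_{\xi,\eta^t}\,S_\xi V^+\otimes S_\eta V^-.
$$
By \eqref{eq-Wtypes}, the sum in Proposition \ref{prop-HD} for $M=F(X)$ is
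$\dim\Hom_{\frk}(\chi\otimes HS_\gamma,X)$. By Berele and Regev \cite{BR}, $HS_\gamma=0$
if $\gamma$ contains the box $(p+1,q+1)$, and for typical $\gamma$ its character is
$$
s_{(\gamma_1-q,\dots,\gamma_p-q)}(\mathbf x)\;
s_{(\gamma^t_1-p,\dots,\gamma^t_q-p)}(\mathbf y)\prod_{i\le p,\ j\le q}(\mathbf x_i+\mathbf y_j).
$$
The last product is the character of $\Spin\otimes(\det^{q/2}\boxtimes\det^{p/2})$. Thus
$\chi\otimes HS_\gamma\cong E_\gamma\otimes\Spin$. Since $\Spin$ is self-dual,
\begin{equation}\label{eq-mult}
\dim\Hom_{\frk}(\chi\otimes HS_\gamma,X)=[X\otimes\Spin:E_\gamma]
\qquad\text{for typical }\gamma.
\end{equation}
In particular, the theorem holds if $F(X)=0$. Otherwise $F(X)$ is irreducible and unitary.

\emph{Central characters.} Let $\gamma$ be typical. Lower the entries \eqref{eq-lg} one
step at a time until they reach \eqref{eq-base}. The $i$-th entry of the first group yields
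the values $\nu=\kappa+j-i$ for the boxes $(i,j)$ in row $i$. The $j$-th entry of the
second group yields the values $\nu=-(\kappa+j-i)$ for the boxes $(i,j)$ with $i>p$. So
\eqref{eq-step} gives
$$
Q_\gamma(t+\half)/Q_\gamma(t-\half)=R_{\lambda(\gamma)}(t)/R_0(t).
$$
A monic polynomial $Q$ is determined by $Q(t+\half)/Q(t-\half)$. By Lemma
\ref{lem-central}, $Q_{F(X)}=Q_\gamma$ if and only if $R_{\lambda(\gamma)}=R_\lambda$. As
$R_\lambda$ has $n$ poles, this holds if and only if $\lambda(\gamma)$ is a permutation of
$\lambda$. The formula for typical $\gamma$ now follows from \eqref{eq-mult}, Theorem
\ref{thm-HP} and Proposition \ref{prop-HD}.

Finally, let $\gamma$ be non-typical with $HS_\gamma\ne0$. Then $\gamma$ is typical for
$(p-d,q-d)$, for some $1\le d\le\min(p,q)$. The function $R_0$ is the same for this pair.
So $R_0(t)Q_\gamma(t+\half)/Q_\gamma(t-\half)$ has at most $n-2d$ poles. Hence
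$Q_\gamma\ne Q_{F(X)}$ and $h_\gamma(F(X))=0$.
\end{proof}

Every weakly fair $\aq(\lambda)$ module whose Dirac index is shown to be nonzero in
\cite{DW} therefore gives an infinite family of unitary $\bbH_m(\half)$-modules with
nonzero Dirac cohomology.

\begin{example}
Dong and Wong exhibit a fair $\aq(\lambda)$ module $X$ of $U(2,4)$ with infinitesimal
character $(\frac32,\frac12,\frac12,-\frac12,-\frac12,-\frac32)$, whose Dirac index is the
trivial $\frk$-type up to sign. Take $a=-8$ and $b=-11$. Then $\kappa=\half$, $m=60$, and
\eqref{eq-deep} holds. The trivial $\frk$-type is $E_\gamma$ for $\gamma=(10,10,4^{10})$.
So $F(X)$ is an irreducible unitary $\bbH_{60}(\half)$-module whose Dirac cohomology
contains $\sigma(\gamma,\emptyset)\otimes S$. \hfill\qed
\end{example}

\section{Passing to $p$-adic groups}

If $\alpha=\beta$, we can choose $a-b$ so that $\kappa=\half$. If $\alpha\ne\beta$, we can
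arrange that $\half<\kappa<1$, and we will move $\kappa$ to $\frac34$. Choose an increasing
homeomorphism $\varphi$ of $\bbR$ with
$$
\varphi(-x)=-\varphi(x),\qquad\varphi(x+1)=\varphi(x)+1,\qquad\varphi(\kappa)=\tfrac34.
$$
The next proof uses the completions of Lusztig \cite{L1}, in the manner of the isomorphisms
with quiver Hecke algebras in \cite{VV}.

\begin{prop}\label{prop-deform}
There is an equivalence $M\mapsto M^\varphi$ between the finite-dimensional modules with
real weights of $\bbH_m(\kappa)$ and of $\bbH_m(\frac34)$. It applies $\varphi$ to the
coordinates of the weights, commutes with coinduction and preserves the restriction to $W$.
An irreducible $M$ is tempered, or unitary, if and only if $M^\varphi$ is.
\end{prop}

\begin{proof}
For $0\le t\le1$, put $\varphi_t=(1-t)\,\mathrm{id}+t\varphi$ and
$\kappa_t=\varphi_t(\kappa)$. Fix a $W$-orbit $\Lambda\subset\bbR^m$, and let
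$\widehat\bbH_t$ be the completion of $\bbH_m(\kappa_t)$ at the central character
$\varphi_t(\Lambda)$. It acts faithfully on the completed polynomial representation
$$
\bigoplus_{\nu\in\Lambda}\bbC[[z_1,\dots,z_m]]\,e_\nu,\qquad
u_ie_\nu=(\varphi_t(\nu_i)+z_i)e_\nu,\qquad
s_i=\sigma_i+\frac{k_i}{\alpha_i(u)}(1-\sigma_i).
$$
Here $\sigma_i$ is the natural action of the reflection, and $(\alpha_i(u),k_i)$ is
$(u_i-u_{i+1},1)$ for $i<m$ and $(u_m,\kappa_t)$ for $i=m$. Define
$$
\psi_{i,\nu}=\begin{cases}
e_\nu\,\alpha_i(z)^{-1}(1-\sigma_i)&\text{if }\alpha_i(\varphi_t\nu)=0,\\
e_\nu\,\alpha_i(z)\,\sigma_i&\text{if }\alpha_i(\varphi_t\nu)=k_i,\\
e_\nu\,\sigma_i&\text{otherwise}.\end{cases}
$$
Which case occurs does not depend on $t$. In each case $e_\nu s_i=g\,\psi_{i,\nu}+g'e_\nu$,
for power series $g,g'$ which depend continuously on $t$, with $g$ invertible. So all the
$\widehat\bbH_t$ are the same algebra of operators $\widehat\bbH$, generated by the
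$e_\nu$, the power series and the $\psi_{i,\nu}$. The same holds for the parabolic
subalgebras.

Thus $M$ lies in a continuous family of $\bbH_m(\kappa_t)$-modules $M_t$, and we put
$M^\varphi=M_1$. The restriction to $W$ is constant by continuity. Since $\varphi$ is odd
and increasing, condition \eqref{eq-nontemp} is preserved.

Let $M$ be irreducible. The Hermitian duals $M_t^h$ form a continuous family of irreducible
$\widehat\bbH$-modules. There are finitely many irreducible $\widehat\bbH$-modules, so this
family is constant up to isomorphism. Hence, if one $M_t$ is Hermitian, all of them are.
Their invariant forms then make up a real line which varies continuously with $t$, and
whose nonzero elements are nondegenerate. So definiteness does not depend on $t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-padic}]
The algebra $\bbH_m(\half)$ is the graded version, at real central character, of the
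Iwahori--Hecke algebra of $SO(2m+1,\mathsf k)$. Likewise $\bbH_m(\frac34)$ is that of the
non-split inner form of $PGSp(4m,\mathsf k)$, see \cite{L1,L2}. Indeed, the Levi factor of
a minimal parabolic of the latter is, up to isogeny, a product of $m$ copies of the
multiplicative group of the quaternion division algebra. The square root of its modulus
character has exponents $2(m-i)+\frac32$ in the reduced norms, and $\frac34$ is the ratio
of $\frac32$ to the step $2$.

By \cite{BM} for the first group and \cite{BC} for the second, the irreducible modules with
real weights correspond bijectively to the irreducible Iwahori-spherical representations
with real central character, and unitarity is preserved in both directions. The weights of
$F(X)$ are real by \eqref{eq-lower}. Let $\pi(X)$ correspond to $F(X)$ if $\alpha=\beta$,
and to $F(X)^\varphi$ otherwise. Now apply Theorem \ref{thm-main}(a) and Proposition
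\ref{prop-deform}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-cover}]
Put $\delta=\frac34-\kappa$, and let $F'$ be the functor attached to $a+\delta$ and
$b-\delta$. Its parameter is $\frac34$. The type $(\alpha+\delta,\beta-\delta)$ becomes
$(\half,0)$ after a twist by a unitary character. For $x\in\bbR$, define $x'$ by
$\hat x'-\half=\varphi(\hat x-\half)$. This does not change when $a$ and $b$ are decreased
by the same integer. Given $\lambda$, take $a$ sufficiently negative for $\lambda$ and for
$\lambda'$.

Let $X_0$ be a relative discrete series of type $(\alpha,\beta)$, see \cite{Wo}. The values
$\hat x-\half$ for its Harish-Chandra parameter lie in $\kappa+\bbZ$ in the first block and
in $-\kappa+\bbZ$ in the second. So $x\mapsto x'$ adds $\delta$ to the first block and
$-\delta$ to the second, and it preserves the order of the entries. Let $X_0'$ be the
relative discrete series with the new parameter. By Blattner's formula, its $\frk$-types
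are those of $X_0$ twisted by $\det^\delta\boxtimes\det^{-\delta}$. Thus $F(X_0)^\varphi$
and $F'(X_0')$ are irreducible tempered modules with the same restriction to $W$. They are
isomorphic by Theorem \ref{thm-LH}(b).

Any irreducible $X$ is a composition factor of a module $I=I(x_1,y_1;\dots;x_d,y_d;X_0)$
with $X_0$ a relative discrete series. By Propositions \ref{prop-ind} and
\ref{prop-deform},
$$
F(I)^\varphi\cong F'\big(I(x_1',y_1';\dots;x_d',y_d';X_0')\big).
$$
Hence $F(X)^\varphi\cong F'(X')$ for a unique irreducible $X'$ with infinitesimal character
$\lambda'$. The same argument for $\varphi^{-1}$ gives the inverse map. By Theorem
\ref{thm-main}(a) and Proposition \ref{prop-deform}, $X$ is unitary if and only if $X'$ is.
\end{proof}

\end{document}
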